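# Cryo-EM Reconstruction in Smoothed Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a band-limited molecule from noisy tomographic images taken in unknown orientations. We give an algorithm, Query Propagation, whose sample size and running time are polynomial in the bandwidth $L$, the number of shells $S$, the noise level and the inverse precision. It succeeds on a small random perturbation of any molecule with $S\gtrsim L^{c}$ shells, for any fixed $c>0$, and the law of the orientations may be unknown and non-uniform. It also solves smoothed orbit recovery over $SO(3)$ in polynomial time, where the previous bound was quasi-polynomial. The algorithm resembles the seed, step and projection scheme of Aamari and Knop, with polynomial statistical queries in place of points of a manifold.

## 1 Introduction

Single-particle cryo-electron microscopy (cryo-EM) produces many two-dimensional projections of one molecule. Each is taken in an unknown orientation, and the noise can be too strong for that orientation to be estimated. The clean images lie on a three-dimensional manifold, so the task is an instance of manifold estimation under heavy noise.

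Averages over many images are known to carry much information about the molecule. This paper addresses the computational question: can the molecule be recovered with polynomially many images and operations?

### 1.1 Context

**Recovery from Moments.** The use of moments goes back to Kam [Kam80]. At high noise, the sample size grows like $\sigma^{2d}$, where $d$ is the order of the moments needed to identify the signal [BBK+23]. Already for planar rotations, $d$ grows with the bandwidth in the worst case [BNR19], which is why some genericity is assumed.

For generic molecules and uniform orientations, third moments determine the answer up to a finite list in suitable models [BBK+23, FLS+24]. Non-uniform orientations are studied in [SKK+20, KMSX25]. These works do not give polynomial bounds in the bandwidth on both time and sample size.

**Efficient Algorithms.** Polynomial algorithms exist for cyclic shifts and planar rotations [PWB+19, MW19], and for molecules made of point masses [BKK+23].

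For band-limited signals and the group $SO(3)$, the strongest guarantee we know is due to Liu and Moitra [LM21]. It concerns the *unprojected* problem, in which the whole rotated signal is observed, with uniform rotations. After a Gaussian perturbation of size $\delta$, they recover the signal at a cost of $(L/\delta)^{O(\log L)}$ times a polynomial in the noise level and the inverse precision. Their method is frequency marching (see also [BGPS17, BEKK25]), which solves for high frequencies in terms of low ones. Each of its logarithmically many rounds may multiply the error by a polynomial factor. For the projected problem with band-limited molecules, we know of no polynomial guarantee.

**Manifold Estimation with Statistical Queries.** Manifold fitting under large Gaussian noise is possible, but the sample bound of [FILN23] is exponential in $(\sigma/\varepsilon)^2$.

Aamari and Knop [AK20] estimate a manifold from approximate averages alone, that is, from statistical queries [Kea98]. Their algorithm starts at a seed and repeatedly takes a tangent step, which leaves the manifold, followed by a projection, which returns to it. The projection keeps errors from compounding along a long walk. Their queries are supported on small balls, and heavy Gaussian noise makes such averages too expensive to estimate.

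### 1.2 Contribution

#### 1.2.1 Main Results

A molecule consists of $S$ functions of degree at most $L$ on the sphere, one per shell of its Fourier transform. We perturb its coefficients by Gaussians of size $\delta$. The law of the orientations is unknown, and is only assumed to dominate $\alpha$ times the uniform law.

- **[Projected model]** Fix $c>0$. If $S\ge C_0(c)L^c$, Theorem 5.2 recovers the molecule to precision $\varepsilon$, up to a rotation or reflection, using
$$\Big(\frac{2SL(1+\sigma)}{\alpha\delta\varepsilon}\Big)^{C(c)}$$
images and operations. This includes the usual discretization $S\asymp L$.
- **[Unprojected model]** Theorem 5.3 gives the same bound with an absolute exponent, up to a rotation, for every $S\ge1$ and $L\ge50$. This replaces the quasi-polynomial bound of [LM21] by a polynomial one, and drops the uniformity of the rotations.

We use moments of a large constant order. Our power of $\sigma$ is therefore worse than the $\sigma^6$ of third-moment methods.

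#### 1.2.2 Query Propagation Algorithm

A radial line of a clean image is a point $F(u)\in\mathbb R^S$ of a surface parametrized by the direction $u\in\mathbb S^2$. Under Gaussian noise, the affordable queries are polynomials of bounded degree in this point. We look for such polynomials whose values on the surface are the spherical harmonics of $u$. The molecule then follows by linear regression.

We build these polynomials with a scheme resembling that of [AK20], applied to the queries themselves.

- *(Seed)* Find three polynomials that return the coordinates of $u$.
- *(Step)* Multiply the current polynomial by the seed. This raises its frequency in $u$ by one, but leaves the space of affordable queries.
- *(Projection)* Return to that space, changing the values on the surface as little as possible.

The step is a multiplication by an almost unit quaternion, and the projection is onto a convex set. Neither expands the error appreciably, so errors add up instead of multiplying. We take the idea of using a projection to keep errors from compounding from [AK20], but use none of its theorems.

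#### 1.2.3 The Routines

The seed is found from the fact that linear functions satisfy a linear relation along every great circle. A similar property underlies the center-of-mass operators of [CSSS10], which are built from detected common lines. We test it on polynomials, using averages only.

The projection is a convex least-squares problem. Reducing products through a moment matrix is a familiar device in polynomial optimization [HL05].

#### 1.2.4 Smoothed Analysis Techniques

The algorithm needs the required polynomials to exist and to have moderate coefficients. As in smoothed tensor decomposition [BCMV14], this is a lower bound on the least singular value of a matrix with dependent entries.

We first construct one well-conditioned molecule. Polynomial anti-concentration transfers its determinants to any perturbed molecule. A potential argument, in the spirit of [BSS12], then turns determinant bounds for independent groups of shells into a least singular value bound.

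## 2 Preliminaries

### 2.1 Spherical Harmonics

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$ of the uniform probability measure on $\mathbb S^2$. Let $V_\ell$ be the space of real spherical harmonics of degree $\ell$. Put $\mathcal A_D=\bigoplus_{\ell\le D}V_\ell$, which has dimension $(D+1)^2$, and let $\Pi_D$ be the orthogonal projection onto it. The component of $a$ in $V_\ell$ is $a_\ell$.

The Legendre and Chebyshev polynomials are $P_\ell$ and $T_\ell$. The projection onto $V_\ell$ has kernel $(2\ell+1)P_\ell(u\cdot u')$. For $a\in\mathcal A_D$ and Haar-distributed $g\in SO(3)$,
$$\|a\|_\infty\le(D+1)\|a\|,\qquad \mathbb E\,a(gu)a(gu')=\sum_\ell\|a_\ell\|^2P_\ell(u\cdot u').\tag{1}$$

We use Adams' formula [Ada78]:
$$P_jP_{\ell'}=\sum_\ell(2\ell+1)W(\ell,j,\ell')P_\ell .$$
The coefficient $W$ is symmetric, and vanishes unless $(\ell,j,\ell')=(y+z,\,x+z,\,x+y)$ for integers $x,y,z\ge0$. In that case, with $s=x+y+z$ and $\beta_n=4^{-n}\binom{2n}{n}$,
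$$W=\frac{\beta_x\beta_y\beta_z}{(2s+1)\beta_s}\asymp\big[(s+1)(x+1)(y+1)(z+1)\big]^{-1/2}.\tag{2}$$
Evaluating at $1$ gives $\sum_\ell(2\ell+1)W(\ell,j,\ell')=1$.

Constants $c,C$ may change from line to line, except for the exponent $c$ in $S\ge C_0L^c$. Subscripts indicate what they depend on.

### 2.2 Statistical Models

A *molecule* is $F=(f_1,\dots,f_S)\in\mathcal A_L^S$, with $L\ge1$ and $\|F\|^2=\sum_s\|f_s\|^2$. It represents the real (Hartley) form of the Fourier transform on $S$ shells. By the Fourier slice theorem, a tomographic projection restricts it to a great circle. This is the shell model of [BBK+23]. Write $u_\theta=(\cos\theta,\sin\theta,0)$.

**Definition 2.1.** Let $\nu$ be an unknown probability measure on $SO(3)$ with $\nu\ge\alpha\cdot\mathrm{Haar}$. We observe independent copies of $y=x+\sigma\xi$. Here $\sigma$ is known, $\xi$ is standard Gaussian and independent of $g\sim\nu$, and $x$ is the coefficient vector, in an orthonormal basis, of

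- the $S$ trigonometric polynomials $\theta\mapsto F(gu_\theta)$, in the *projected model*;
- the molecule $F\circ g$, in the *unprojected model*.

**Definition 2.2.** A *$\delta$-smoothed* molecule, for $0<\delta\le1$, is $F=F^0+\delta\Xi$. Here $F^0$ is arbitrary with $\|F^0\|\le1$, and $\Xi$ is standard Gaussian in $\mathcal A_L^S$.

Let $\mathcal P_k$ be the space of polynomials of degree at most $k$ on $\mathbb R^S$. We write $|p|$ for the Euclidean norm of the coefficients of $p$, and $p^F=p\circ F\in\mathcal A_{kL}$.

**Definition 2.3.** For $\kappa\ge1$, the molecule $F$ is *$(k,\kappa)$-spanning* if every $a\in\mathcal A_L$ equals $p^F$ for some $p\in\mathcal P_k$ with $|p|\le\kappa\|a\|$.

### 2.3 Statistical Query Framework

Let $\mu$ be the law of $gu_0$, and let $\|\cdot\|_\mu$ be the norm of $L^2(\mu)$. Then $\sqrt\alpha\,\|a\|\le\|a\|_\mu\le\|a\|_\infty$. The algorithm sees the data only through two quadratic forms:
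$$\mathsf Q(p)=\|p^F\|_\mu^2\quad(p\in\mathcal P_{2k}),$$
$$\mathsf N(p)=\mathbb E_{g\sim\nu}\big[p^F(gu_{\pi/3})+p^F(gu_{-\pi/3})-p^F(gu_0)\big]^2\quad(p\in\mathcal P_k).$$

**Definition 2.4.** Quadratic forms $\hat{\mathsf Q},\hat{\mathsf N}$ are *$\tau$-valid* if
$$\mathsf Q\le\hat{\mathsf Q}\le\mathsf Q+\tau|\cdot|^2,\qquad \mathsf N\le\hat{\mathsf N}\le\mathsf N+\tau|\cdot|^2 .$$

To obtain valid forms, it suffices to estimate each matrix entry within $\tau/(2\dim\mathcal P_{2k})$, even with adversarial errors, and to add $\frac\tau2|\cdot|^2$. Samples provide such estimates.

**Lemma 2.1.** Let $y=x+\sigma\xi\in\mathbb R^n$ with $|x|\le R$. With probability $1-\eta$, all moments of $x$ of order at most $d$ can be estimated within $\tau$ from $(2n(1+R+\sigma))^{C_d}/(\tau^2\eta)$ samples.

*Proof.* For a multi-index $\gamma$, let $H_\gamma(y)=\mathbb E_{\xi'}(y+\mathrm i\sigma\xi')^\gamma$, with $\xi'$ standard Gaussian. This Hermite polynomial satisfies $\mathbb E[H_\gamma(y)\mid x]=x^\gamma$. Its second moment is at most $C_d(1+R+\sigma)^{2d}$. Apply Chebyshev's inequality and a union bound. ∎

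Time counts arithmetic operations. The algorithm solves symmetric eigenproblems and convex programs over balls or trace-bounded semidefinite matrices. We treat these solutions as exact. Inverse-polynomial accuracy is attainable in polynomial time and only changes the constants below.

## 3 Query Propagation Algorithm

The algorithm uses a seed $\omega\in\mathcal P_k^3$ and a projection routine
$$\mathrm{Proj}:\mathcal P_{2k}\to\mathcal C:=\{p\in\mathcal P_k:|p|\le\kappa\}.$$

Fix a quadrature rule on $\mathbb S^2$ that is exact on $\mathcal A_{2L}$, with $O(L^2)$ nodes $v$ and positive weights $w_v$. The Gauss–Legendre product rule will do. Expand the reproducing kernel of $\mathcal A_L$ as
$$K_L=\sum_{\ell\le L}(2\ell+1)P_\ell=\sum_{j\le L}\gamma_jT_j .$$
Since $|K_L|\le(L+1)^2$ on $[-1,1]$, we have $|\gamma_j|\le2(L+1)^2$.

For each node $v$, complete $v$ to an orthonormal basis $(v,v',v'')$. Define a linear isometry from $\mathbb R^3$ into the quaternions by
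$$q_v(u)=u\cdot v+(u\cdot v')\,\mathbf i+(u\cdot v'')\,\mathbf j .$$

> **Algorithm 1: Query Propagation**
>
> 1. For each node $v$, set $\pi_{v,0}=1$.
> 2. For each $v$ and $j=0,\dots,L-1$, form the quaternion-valued polynomial $q_v(\omega)\,\pi_{v,j}$. Apply $\mathrm{Proj}$ to its four components, and call the result $\pi_{v,j+1}$.
> 3. For each $Y$ in an orthonormal basis of $\mathcal A_L$, return
> $$p_Y=\sum_vw_vY(v)\sum_{j\le L}\gamma_j\operatorname{Re}\pi_{v,j}.$$

**Theorem 3.1 (Properties of Query Propagation).** Assume that there are $O\in O(3)$ and $\zeta\le1/L$ such that:

(i) $|\omega^F(u)-Ou|\le\zeta$ for all $u\in\mathbb S^2$;

(ii) for every $r$ submitted to $\mathrm{Proj}$ and every $a\in\mathcal A_L$ with $\|a\|\le1$,
$$\|\mathrm{Proj}(r)^F-a\|_\mu\le\|r^F-a\|_\mu+\zeta .$$

Then every output satisfies $|p_Y|\le2(L+1)^4\kappa$ and $\|p_Y^F-Y\circ O\|_\mu\le18(L+1)^5\zeta$.

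The theorem rests on the following lemma, proved in Appendix A, which says that errors grow only linearly along the walk.

**Lemma 3.1.** Under (i) and (ii), for all $v$ and all $j\le L$,
$$\big\|\operatorname{Re}\pi_{v,j}^F-T_j(Ou\cdot v)\big\|_\mu\le9L\zeta .$$

*Proof of Theorem 3.1.* The quadrature is exact on $\mathcal A_{2L}$, so
$$Y(Ou)=\sum_vw_vY(v)\sum_j\gamma_jT_j(Ou\cdot v).$$
Moreover $\sum_vw_v=1$, $|Y(v)|\le L+1$ and $\sum_j|\gamma_j|\le2(L+1)^3$. The two bounds now follow from $\operatorname{Re}\pi_{v,j}\in\mathcal C$ and from Lemma 3.1. ∎

## 4 Routines with Statistical Queries

In this section $F$ is $(k,\kappa)$-spanning, $\|F\|\le B$ with $B\ge1$, and $\hat{\mathsf Q},\hat{\mathsf N}$ are $\tau$-valid. Put $\Gamma=2SLB\kappa/\alpha$. We write $s\lesssim t$ for $s\le\Gamma^{C_k}t$, and assume $\tau\le\Gamma^{-C_k}$ for a large enough constant. The proofs are in Appendix B.

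### 4.1 Projection

Let $\mathrm{Proj}(r)$ be a minimizer of $\hat{\mathsf Q}(p-r)$ over $p\in\mathcal C$.

**Theorem 4.1.** For all $r\in\mathcal P_{2k}$ and all $a\in\mathcal A_L$ with $\|a\|\le1$,
$$\|\mathrm{Proj}(r)^F-a\|_\mu\le\|r^F-a\|_\mu+\sqrt\tau\,(|r|+\kappa).$$

### 4.2 Seed

Since $u_{\pi/3}+u_{-\pi/3}=u_0$, the form $\mathsf N$ vanishes on $p$ whenever $p^F$ is linear. We therefore look for a vector of polynomials that almost annihilates $\mathsf N$ and has almost unit length on the surface.

Let $\mathbf m$ be the vector of monomials of degree at most $k$, and identify $\hat{\mathsf N}$ with its matrix.

1. Minimize the convex function $\operatorname{tr}(\hat{\mathsf N}Z)+\hat{\mathsf Q}(\mathbf m^\top Z\mathbf m-1)$ over $Z\succeq0$ with $\operatorname{tr}Z\le\kappa^2$.
2. Put $\mathbf p=Z^{1/2}\mathbf m$, and let $\hat C$ be the Gram matrix of its entries for $\hat{\mathsf Q}$.
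3. Return $\omega=U^\top\mathbf p$, where the columns of $U$ are three top orthonormal eigenvectors of $\hat C$.

**Theorem 4.2.** We have $\sum_i|\omega_i|^2\le\kappa^2$, and there is $O\in O(3)$ with $\sup_u|\omega^F(u)-Ou|\lesssim\sqrt\tau$.

## 5 Reconstruction with Statistical Queries

Combining the two routines with Query Propagation gives a deterministic guarantee. The results of this section are proved in Appendices D and E.

**Theorem 5.1.** In the setting of Section 4, a deterministic algorithm running in time $(\Gamma/\tau)^{C_k}$ outputs $\hat F$ with
$$\|\hat F-F\circ O^{-1}\|\le\Gamma^{C_k}\sqrt\tau,$$
where $O$ is the matrix of Theorem 4.2.

### 5.1 Projected Model

**Proposition 5.1.** For each $c\in(0,1]$ there are $k,C_0,C$ such that the following holds. If $S\ge C_0L^c$, then a $\delta$-smoothed molecule is $(k,(2SL/\delta)^C)$-spanning with probability at least $1-e^{-\sqrt S}$.

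**Theorem 5.2.** Fix $c\in(0,1]$ and let $S\ge C_0(c)L^c$. There is an algorithm, taking $\sigma,\alpha,\delta$ and $\varepsilon,\eta\in(0,1)$ as parameters, with the following property. With probability at least $1-2e^{-\sqrt S}$, a $\delta$-smoothed molecule $F$ is such that, for every $\nu\ge\alpha\cdot\mathrm{Haar}$, the algorithm uses at most
$$\Big(\frac{2SL(1+\sigma)}{\alpha\delta\varepsilon\eta}\Big)^{C(c)}\tag{3}$$
projected images and operations, and with probability at least $1-\eta$ outputs $\hat F$ with
$$\min_{O\in O(3)}\|\hat F-F\circ O\|\le\varepsilon .$$

The reflection cannot be removed, because a molecule and its mirror image have the same set of projections.

### 5.2 Unprojected Model

When the whole rotated signal is observed, one shell can generate many others. For $1\le\ell\le L_1:=\lfloor L/50\rfloor$ and $0\le a\le L-\ell$, define
$$\phi_{\ell,a}=\big((f_1)_a\,(f_1)_{a+\ell}\big)_\ell\in V_\ell .$$
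Let $F^+$ be the molecule $F$ with these shells appended.

**Proposition 5.2.** If $L\ge50$ and $F$ is $\delta$-smoothed, then $F^+$ is $(100,(2L/\delta)^C)$-spanning with probability at least $1-2e^{-L}$.

**Theorem 5.3.** In the unprojected model, let $S\ge1$ and $L\ge50$. With probability at least $1-3e^{-L}$ over the perturbation, the conclusion of Theorem 5.2 holds with an absolute exponent in (3) and with $SO(3)$ in place of $O(3)$.

## 6 Further Directions

The exponents are large, and we have not tried to reduce them. We do not know whether polynomial time can be combined with the $\sigma^6$ sample size of third moments.

In the projected model, the algorithm reads only three radial lines of each image, and this forces $S$ to grow with $L$. The case of boundedly many shells remains open. In-plane translations, the microscope's transfer function and mixtures of conformations are not treated.

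## Appendix A. Proof of the Properties of Query Propagation

*Proof of Lemma 3.1.* Put $q(u)=q_v(Ou)$. This is a unit quaternion with real part $Ou\cdot v$, so $\operatorname{Re}q^j=T_j(Ou\cdot v)$. The components of $q^j$ lie in $\mathcal A_j$ and are bounded by $1$.

Let $e_j=\|\pi_{v,j}^F-q^j\|_\mu$ and $\tilde q=q_v(\omega^F)$. By (i), $|\tilde q-q|\le\zeta$ everywhere. The quaternion norm is multiplicative, and
$$\tilde q\,\pi^F_{v,j}-q^{j+1}=\tilde q\,(\pi^F_{v,j}-q^j)+(\tilde q-q)\,q^j .$$
The left side therefore has $\mu$-norm at most $(1+\zeta)e_j+\zeta$. Applying (ii) to the four components adds at most $2\zeta$, so
$$e_{j+1}\le(1+\zeta)e_j+3\zeta .$$
Since $e_0=0$ and $\zeta\le1/L$, we obtain $e_j\le3j\zeta(1+\zeta)^j\le9L\zeta$. ∎

## Appendix B. Projection and Seed Routines

*Proof of Theorem 4.1.* By the spanning property, $a=p_a^F$ for some $p_a\in\mathcal C$. The set $\mathcal C$ is convex and $\hat{\mathsf Q}$ is positive semidefinite, so projecting does not increase the $\hat{\mathsf Q}$-distance to $p_a$. Hence
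$$\|\mathrm{Proj}(r)^F-a\|_\mu^2\le\hat{\mathsf Q}(\mathrm{Proj}(r)-p_a)\le\hat{\mathsf Q}(r-p_a)\le\|r^F-a\|_\mu^2+\tau(|r|+\kappa)^2.\qquad∎$$

The seed requires a spectral gap for $\mathsf N$.

**Lemma B.1.** If $p\in\mathcal P_k$ and $a=p^F$, then $\mathsf N(p)\ge\frac\alpha2\|a-a_1\|^2$.

*Proof.* By (1) and $\nu\ge\alpha\cdot\mathrm{Haar}$,
$$\mathsf N(p)\ge\alpha\sum_\ell\lambda_\ell\|a_\ell\|^2,\qquad\lambda_\ell=3+2P_\ell(-\tfrac12)-4P_\ell(\tfrac12).$$
For even $\ell$, $\lambda_\ell=3-2P_\ell(\frac12)\ge1$. For odd $\ell$, $\lambda_\ell=3-6P_\ell(\frac12)$. In particular $\lambda_1=0$, and $\lambda_3>3$ because $P_3(\frac12)=-\frac7{16}$.

Bernstein's inequality $P_\ell(\cos\theta)^2\le2/(\pi\ell\sin\theta)$ [Sze75, Theorem 7.3.3] gives $|P_\ell(\frac12)|\le0.39$ for $\ell\ge5$. Thus $\lambda_\ell\ge\frac12$ for all $\ell\neq1$. ∎

*Proof of Theorem 4.2.* The entries of $\mathbf p$ satisfy $\sum_i|p_i|^2=\operatorname{tr}Z\le\kappa^2$, which gives the first claim.

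The three coordinate functions on $\mathbb S^2$ have norm $1/\sqrt3$. They are therefore represented by polynomials $p^*_1,p_2^*,p_3^*$ with $\sum_i|p_i^*|^2\le\kappa^2$. The matrix $\sum_ip_i^*p_i^{*\top}$ is feasible, and its objective value is zero for the exact forms. So the minimizer satisfies
$$\sum_i\mathsf N(p_i)+\mathsf Q(\mathbf p^\top\mathbf p-1)\lesssim\tau .$$

By Lemma B.1 and (1), there is a matrix $A$ with three columns such that
$$\sup_u|\mathbf p^F(u)-Au|\lesssim\sqrt\tau,\qquad\sup_u\big||\mathbf p^F(u)|^2-1\big|\lesssim\sqrt\tau .$$
It follows that $\|A^\top A-I\|\lesssim\sqrt\tau$, and that $\|\hat C-A\Sigma A^\top\|\lesssim\sqrt\tau$, where
$$\Sigma=\int uu^\top\,d\mu\succeq\tfrac\alpha3I .$$

The matrix $A\Sigma A^\top$ has rank at most three, so the fourth eigenvalue of $\hat C$ is $\lesssim\sqrt\tau$. Let $U_\perp$ complete $U$ to an orthogonal matrix. Then
$$\tfrac\alpha3\|U_\perp^\top A\|^2\le\|U_\perp^\top A\Sigma A^\top U_\perp\|\lesssim\sqrt\tau .$$
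Hence $(U^\top A)^\top(U^\top A)=A^\top A-A^\top U_\perp U_\perp^\top A$ is within $\lesssim\sqrt\tau$ of $I$. By the singular value decomposition, $U^\top A$ is within $\lesssim\sqrt\tau$ of an orthogonal matrix $O$. Finally,
$$\omega^F(u)-Ou=(U^\top A-O)u+U^\top(\mathbf p^F(u)-Au),$$
and both terms are $\lesssim\sqrt\tau$. ∎

## Appendix C. Building a Well-Conditioned Molecule

### C.1 The Statement

For a block $G=(G_{l,i})_{l\le k,\,i\le b}\in\mathcal A_L^{kb}$, define the linear map
$$M(G):\mathcal A_{kL}\to\mathbb R^{b^k},\qquad\lambda\mapsto\big(\langle\lambda,\,G_{1,i_1}\cdots G_{k,i_k}\rangle\big)_{i_1,\dots,i_k}.$$
Its entries are polynomials of degree $k$ in $G$. By (1), $\|M(G)\|\le((L+1)\|G\|)^k$.

**Proposition C.1.** For all $k,L\ge1$, there are $b\le C_kL^{5/k}$ and a block $G^*$ with $\|G^*\|\le1$ such that
$$|M(G^*)\lambda|\ge(2L)^{-C_k}\|\lambda\|\quad\text{for all }\lambda\in\mathcal A_{kL}.$$

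### C.2 Lowering the Degree with Few Multipliers

**Lemma C.1.** Let $D=D'+J$ with integers $D',J\ge0$. Put $n=\min(D',J)+1$ and $\rho=(D+1)/n$. There are $m\le C\rho^4\log^2(D+2)$ functions $h_i\in\mathcal A_J$, with $\|h_i\|\le C(D+1)^C$, such that
$$\sum_i\|\Pi_{D'}(h_i\lambda)\|^2\ge c\,(D+1)^{-3}\|\lambda\|^2\quad\text{for all }\lambda\in\mathcal A_D .$$

*Proof.* Let $h\in\mathcal A_J$ be centered Gaussian with covariance $\sum_{j\le J}P_j(u\cdot u')$. Define $X_0:\mathcal A_D\to\mathcal A_{D'}$ by $X_0\lambda=\Pi_{D'}(h\lambda)$. Multiplying kernels and using Adams' formula, we see that $\mathbb EX_0^\top X_0$ acts on $V_\ell$ by the scalar
$$\psi(\ell)=\sum_{j\le J}\sum_{\ell'\le D'}(2\ell'+1)W(\ell,j,\ell').$$

*Step 1: a lower bound on $\psi$.* Put $t=D+1-\ell$. We claim that
$$\psi(\ell)\ge c\,\rho^{-5/2}\,t^{3/2}\,(D+1)^{-1/2}.\tag{4}$$
Use the coordinates $x,y,z$ of (2), and note that $\min(n,t)\ge t/\rho$. Let $x_0=\lfloor(\min(n,t)-1)/4\rfloor$, and keep only the terms with $x_0/2\le x\le x_0$. For each such $x$:

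- The number of admissible $y$ is $1+\min(\ell,\,D'-x,\,J-x,\,t-1-2x)$. This is at least $\min(\ell+1,n/2,t/2)$, hence at least $(\ell+1)\,t/(2\rho(D+1))$.
- Since $s\le D$ and $y,z\le\ell$, we have $W\ge c\,(D+1)^{-1/2}(x+1)^{-1/2}(\ell+1)^{-1}$.
- We have $\ell'+1\ge n/16$. Indeed, if $t\le n/2$ then $\ell'\ge\ell-J\ge n/2$. Otherwise $\ell'+1\ge x+1\ge\min(n,t)/8$.

The sum of $(x+1)^{-1/2}$ over the retained $x$ is at least $\frac12\sqrt{x_0+1}\ge c\sqrt{t/\rho}$. Multiplying these four bounds gives (4).

*Step 2: an upper bound on the other side.* Let $X=X_0\psi^{-1/2}$, so that $\mathbb EX^\top X=I$. By the same kernel computation, $\mathbb EXX^\top$ acts on $V_{\ell'}$ by
$$\sum_{j\le J}\sum_{\ell\le D}\frac{(2\ell+1)W(\ell,j,\ell')}{\psi(\ell)}.$$
When $t\ge n/2$, (4) gives $1/\psi\le C\rho^4/(D+1)$. Since $\sum_\ell(2\ell+1)W=1$ for each $j$, these terms contribute at most $C\rho^4$.

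When $t<n/2$, we have $y\ge\ell-J\ge n/2$, $z\ge\ell-D'\ge n/2$ and $s+1\ge(D+1)/2$. So
$$(2\ell+1)W\le C(D+1)^{1/2}\,n^{-1}(x+1)^{-1/2}.$$
For fixed $\ell$ and $\ell'$, distinct values of $j$ give distinct values of $x<t$. Summing over $j$ and dividing by (4) gives at most $C\rho^{7/2}/t$. Summing over $t$, we obtain
$$\|\mathbb EXX^\top\|\le K:=C\rho^4\log(D+2).$$

*Step 3: sampling.* Write $X=\sum_a\xi_aB_a$ with independent standard Gaussians $\xi_a$. Wick's formula and the Cauchy–Schwarz inequality give
$$\mathbb E\|X^\top X\lambda\|^2\le\|\lambda\|^2+2\sum_{a,a'}\|B_a^\top B_{a'}\lambda\|^2\le(1+2K)\|\lambda\|^2 .$$
Put $\theta=1/(1+2K)$. From $e^{-s}\le1-s+s^2/2$ for $s\ge0$, we get $\mathbb Ee^{-\theta X^\top X}\preceq(1-\theta/2)I$.

Take $m$ independent copies $h_i$, with associated maps $X_i$. Iterating the Golden–Thompson inequality as in [AW02] yields
$$\mathbb E\operatorname{tr}\exp\Big(-\theta\sum_iX_i^\top X_i\Big)\le(D+1)^2e^{-m\theta/2}.$$
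For $m=\lceil CK\log(D+2)\rceil$, Markov's inequality gives $\sum_iX_i^\top X_i\succeq I$ with probability at least $3/4$. Also $\sum_i\|h_i\|^2\le4m(J+1)$ with probability at least $3/4$. Choose an outcome where both hold. The lemma follows, since (4) and $\rho\le D+1$ give $\psi\ge c(D+1)^{-3}$. ∎

### C.3 Grouping the Multipliers

*Proof of Proposition C.1.* Put $d_l=\lfloor(L/2)^{1-l/k}\rfloor$ for $0\le l<k$, and $d_k=0$. Let $e_l=d_{l-1}-d_l\in[0,L/2]$. We lower the degree from $kL$ to $0$ by $2k$ applications of Lemma C.1.

- The first $k$ applications use $J=L-e_1,\dots,L-e_k$, and end at degree $d_0$. In each, $n\ge L/2$, so $\rho\le2(k+1)$.
- The last $k$ use $J=e_1,\dots,e_k$, and pass through $d_1,\dots,d_k$. If $(L/2)^{1/k}\ge2$, then $e_l\ge d_l$ and $\rho\le(L/2)^{1/k}+1$. Otherwise $L$, and hence $\rho$, is bounded in terms of $k$.

If $h'\in\mathcal A_{D'-D''}$, then $\Pi_{D''}(h'\,\Pi_{D'}(h\lambda))=\Pi_{D''}(h'h\lambda)$. The $2k$ inequalities therefore compose to
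$$\sum\langle\lambda,\,h^{(1)}\cdots h^{(2k)}\rangle^2\ge(2L)^{-C_k}\|\lambda\|^2,$$
where each $h^{(l)}$ ranges over the multipliers of the $l$th application.

Let the $l$th row of $G^*$ list all products $h^{(l)}h^{(k+l)}$. They have degree at most $(L-e_l)+e_l=L$. Their number is at most $C_kL^{4/k}\log^4(L+2)\le C_kL^{5/k}$, and their norms are at most $(2L)^{C_k}$. Pad the rows with zeros to a common length $b$, and rescale so that $\|G^*\|\le1$. ∎

## Appendix D. Smoothed Molecules Are Spanning

We use the Carbery–Wright inequality [CW01, Theorem 8]. If $p\neq0$ is a polynomial of degree at most $d$ and $\xi$ is standard Gaussian, then
$$\Pr\big(|p(\xi)|\le s\,\|p\|_2\big)\le Cd\,s^{1/d},\qquad\text{where }\|p\|_2^2=\mathbb E\,p(\xi)^2.\tag{5}$$

### D.1 Determinants for One Block

For a linear map $M$ and a subspace $V$, write $\Delta_V(M)=\det\big((M|_V)^\top M|_V\big)$.

**Lemma D.1.** Let $b$ be as in Proposition C.1, with $kb\le S$, and let $G\in\mathcal A_L^{kb}$ be $\delta$-smoothed. There is $R=(2SL/\delta)^{C_k}$ such that, for every subspace $V\subseteq\mathcal A_{kL}$ of dimension $r\ge1$, with probability at least $3/4$,
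$$\|M(G)\|\le R\quad\text{and}\quad\Delta_V(M(G))\ge R^{-2r}.\tag{6}$$

*Proof.* Write $G=G^0+\delta\xi$, with $\xi$ standard Gaussian in dimension $n\le S(L+1)^2$. With probability at least $7/8$ we have $|\xi|\le3\sqrt n$, which gives the first bound.

The polynomial $p(\xi)=\Delta_V(M(G^0+\delta\xi))$ has degree at most $d=2kr\le2k(kL+1)^2$. The point $z=(G^*-G^0)/\delta$ satisfies $|z|\le2/\delta$, and Proposition C.1 gives $p(z)\ge(2L)^{-C_kr}$.

There are at most $(n+1)^d$ orthonormal Hermite polynomials of degree at most $d$. Each is at most $(|z|+\sqrt d)^d$ in absolute value at $z$, because $|\mathrm{He}_j(s)|\le(|s|+\sqrt j)^j$. Expanding $p$ in this basis gives
$$p(z)\le\big(\sqrt{n+1}\,(|z|+\sqrt d)\big)^d\,\|p\|_2 .$$
By (5), $p(\xi)\ge(Cd)^{-d}\|p\|_2$ with probability at least $7/8$. Each loss is a polynomial in $2SL/\delta$ raised to the power $r$, which proves the second bound. ∎

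### D.2 From Determinants to the Least Singular Value

**Lemma D.2.** Let $R\ge1$, and let $M_1,\dots,M_{qm}$ be independent random linear maps on a Euclidean space of dimension $N$. Assume that, for each nonzero subspace $V$, each $M_i$ satisfies the two bounds in (6) with probability at least $3/4$. If $(m/8)^q>N$, then with probability at least $1-qe^{-m/8}$,
$$\sum_iM_i^\top M_i\succeq(16NR^8)^{-q}I .$$

*Proof.* Put $\Lambda=16R^8$ and $t_i=(N\Lambda)^{-i}$. Add the matrices $M_j^\top M_j$ one at a time to a running sum $\Sigma$, in $q$ phases of $m$ terms. Let $n_i$ be the number of eigenvalues of $\Sigma$ that are at most $t_i$ after phase $i$, so that $n_0=N$. We show that $n_{i+1}\le8n_i/m$, except with probability $e^{-m/8}$. This gives $n_q=0$, as required.

We may assume $n_i\ge1$. Put $t=t_i/N$ and $t'=t/\Lambda=t_{i+1}$, and consider the potential
$$\Phi(\Sigma)=\log\det(\Sigma+tI)-\log\det(\Sigma+t'I).$$
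It is nonnegative, and it decreases when $\Sigma$ increases. An eigenvalue contributes at most $\log\Lambda$ to it, and at most $1/N$ if it exceeds $t_i$. At the start of the phase, therefore, $\Phi\le n_i\log\Lambda+1\le2n_i\log\Lambda$.

At a given step, let $V$ be the span of the eigenvectors of $\Sigma$ with eigenvalue at most $t'$, and let $r=\dim V$. Call the next map $M$ *good* if $r=0$ or if $M$ satisfies (6) for $V$. Given the past, this has probability at least $3/4$.

Suppose that $M$ is good and $r\ge1$. Let $M'$ be $M$ followed by the orthogonal projection onto $M(V)$. Then $M'$ has rank $r$, agrees with $M$ on $V$, and satisfies $M'^\top M'\preceq M^\top M$. Put $\theta=t/R^2\le1$. The decrease of $\Phi$ is at least the decrease caused by adding $\theta M'^\top M'$, which equals
$$\log\det\big(I+\theta M'(\Sigma+t'I)^{-1}M'^\top\big)-\log\det\big(I+\theta M'(\Sigma+tI)^{-1}M'^\top\big).$$
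The subtracted term is at most $r\log2$. For the first term, $(\Sigma+t'I)^{-1}$ dominates $1/(2t')$ times the projection onto $V$. That term is thus at least $r\log\frac{\theta}{2t'}+\log\Delta_V(M)$. Altogether, $\Phi$ decreases by at least
$$r\log\frac{\Lambda}{4R^4}=\frac r2\log\Lambda .$$

Throughout the phase, $r\ge n_{i+1}$. By the Azuma–Hoeffding inequality, at least $m/2$ steps are good, except with probability $e^{-m/8}$. In that case $\frac m2\cdot\frac{n_{i+1}}2\le2n_i$, as claimed. ∎

### D.3 Projected Model

*Proof of Proposition 5.1.* Take $k=\lceil10/c\rceil$ and $q=\lceil4/c\rceil$, so that $b\le C_kL^{c/2}$. Let $m=\lfloor S/(qkb)\rfloor$. If $C_0$ is large enough, then $m\ge16q(k+1)^2\sqrt S$. It follows that
$$(m/8)^q>(kL+1)^2\quad\text{and}\quad qe^{-m/8}\le e^{-\sqrt S}.$$

Choose $qm$ disjoint blocks $G_i$ of $kb$ shells each. They are independent and $\delta$-smoothed. By Lemmas D.1 and D.2, with probability at least $1-e^{-\sqrt S}$,
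$$\sum_i|M(G_i)\lambda|^2\ge\kappa^{-2}\|\lambda\|^2\quad\text{for all }\lambda\in\mathcal A_{kL},\qquad\kappa=(2SL/\delta)^{C}.$$
The coordinates of the vectors $M(G_i)\lambda$ are the numbers $\langle\lambda,p^F\rangle$ for distinct monomials $p$ of degree $k$. By duality, the map $p\mapsto p^F$ from $\mathcal P_k$ to $\mathcal A_{kL}$ has a right inverse of norm at most $\kappa$. ∎

### D.4 Unprojected Model

*Proof of Proposition 5.2.* Write $f=f_1$, and let $f_a$ denote its component in $V_a$ throughout this proof. Except with probability $e^{-L}$, we have $\|f\|\le CL$, and hence $\|\phi_{\ell,a}\|\le CL^3$ for all $\ell,a$.

Fix $1\le\ell\le L_1$, and let $I=\{a\le L-\ell:\lfloor a/\ell\rfloor\text{ is even}\}$. The pairs $\{a,a+\ell\}$ for $a\in I$ are disjoint. Their number $m$ satisfies $m\ge L/4\ge4(2\ell+1)$.

For a unit vector $\lambda\in V_\ell$, the variables $\langle\lambda,f_af_{a+\ell}\rangle$, $a\in I$, are independent quadratic polynomials in Gaussians. The bilinear part of each is orthogonal to its lower-order terms, and by (2) it has variance
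$$\delta^4(2a+1)(2a+2\ell+1)\,W(\ell,a,a+\ell)\ge c\,\delta^4L^{-2}.$$
By (5), these variables are all at most $2t$ in absolute value with probability at most $(C\sqrt{tL}/\delta)^m$.

The unit sphere of $V_\ell$ has a net of mesh $t/(CL^3)$ with at most $(CL^3/t)^{m/4}$ points. Take $t=c\,\delta^4L^{-5}$ with $c$ small. A union bound over the net fails with probability at most $e^{-2L}$. Taking a further union bound over $\ell$, we find that with probability at least $1-2e^{-L}$,
$$\max_a|\langle\lambda,\phi_{\ell,a}\rangle|\ge t\|\lambda\|\quad\text{for all }1\le\ell\le L_1\text{ and }\lambda\in V_\ell .$$
By duality, every $h\in\mathcal A_{L_1}$ is then an affine function of the $\phi_{\ell,a}$, with coefficient norm at most $\|h\|/t$.

Finally, $100L_1\ge L$. Apply Proposition C.1 with $(100,L_1)$ in place of $(k,L)$. By duality again, every unit vector of $\mathcal A_L$ is a combination of products of $100$ elements of $\mathcal A_{L_1}$ of norm at most $1$. The number of products and the coefficients are at most $(2L)^C$. Substituting the affine expressions proves the proposition. ∎

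## Appendix E. Proofs of the Main Theorems

*Proof of Theorem 5.1.* Compute the seed and run Query Propagation. Every polynomial submitted to $\mathrm{Proj}$ has $|r|\lesssim1$. By Theorems 4.1 and 4.2, Theorem 3.1 applies with $\zeta\lesssim\sqrt\tau$. Thus
$$|p_Y|\lesssim1,\qquad\|p_Y^F-Y\circ O\|_\mu\lesssim\sqrt\tau .$$

Let $z_s\in\mathcal P_1$ be the $s$th coordinate, so that $z_s^F=f_s$. Minimize $\hat{\mathsf Q}(z_s-\sum_Yc_Yp_Y)$ over $|c|\le B$, and output $\hat f_s=\sum_Yc_YY$.

The coefficients of $f_s\circ O^{-1}$ are feasible and give a value $\lesssim\tau$. The minimizer therefore satisfies $\|f_s-\hat f_s\circ O\|_\mu\lesssim\sqrt\tau$. Since $\|\cdot\|\le\alpha^{-1/2}\|\cdot\|_\mu$, the error bound follows by summing over $s$. The algorithm solves $O(L^3+S)$ convex programs and eigenproblems, each of dimension $S^{O(k)}+O(L^2)$. ∎

*Proof of Theorem 5.2.* By Gaussian concentration, $\|F\|\le B:=1+3(L+1)\sqrt S$ except with probability $e^{-\sqrt S}$. Assume this and the conclusion of Proposition 5.1. Then $\Gamma$ is polynomial in $2SL/(\alpha\delta)$. Take $\tau=\varepsilon^2\Gamma^{-C}$ with $C$ large enough.

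The clean image satisfies $|x|\le(L+1)B$. Each coordinate of $F(gu_\theta)$ is a known linear function of $x$, with coefficient norm $\sqrt{2L+1}$. The entries of $\mathsf Q$ and $\mathsf N$ are thus known combinations of moments of $x$ of order at most $4k$, with polynomially bounded coefficients. Lemma 2.1 yields $\tau$-valid forms within the budget (3), with probability at least $1-\eta$. Theorem 5.1 concludes. ∎

*Proof of Theorem 5.3.* Assume the conclusion of Proposition 5.2 and the bound $\|F\|\le B$ above. Both hold with probability at least $1-3e^{-L}$. The molecule $F^+$ has at most $S+L^2$ shells and polynomially bounded norm.

Products and harmonic components commute with rotations. For every fixed $u$, the vector $F^+(gu)$ is therefore a known quadratic function of $x=F\circ g$, with polynomially bounded coefficients. With $k=100$, the moments of $x$ of order at most $8k$ give valid forms for $F^+$. Applying Theorem 5.1 to $F^+$ and discarding the appended shells yields $\hat F$ within $\varepsilon$ of $F\circ O^{-1}$.

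It remains to remove a possible reflection. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis. By Theorem 4.2, for every $g\in SO(3)$,
$$\det\big[\omega^{F^+}(g\mathbf e_1),\ \omega^{F^+}(g\mathbf e_2),\ \omega^{F^+}(g\mathbf e_3)\big]$$
is within $1/4$ of $\det(Og)=\det O$. This determinant is a known polynomial of degree at most $6k$ in $x$, with polynomially bounded coefficients. The estimated moments give its mean within $1/4$, and hence give $\det O$. If $\det O=-1$, output $u\mapsto\hat F(-u)$. It is within $\varepsilon$ of $F\circ(-O^{-1})$, and $-O^{-1}\in SO(3)$. ∎
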